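\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\M{\mathcal M}\def\F{\mathcal F}\def\L{\mathcal L}
\def\bF{\mathbf F}\def\bV{\mathbf V}\def\bD{\mathbf D}\def\bE{\mathbf E}
\def\al{\alpha}\def\ep{\varepsilon}\def\la{\lambda}\def\w{\omega}\def\G{\Gamma}
\def\ev{\mathrm{ev}}\def\Aut{\mathrm{Aut}}\def\ov{\overline}\def\wt{\widetilde}

\title{\bf A Symplectic Sum Formula for Arbitrary Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

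\begin{abstract}
The symplectic sum formula computes those Gromov-Witten invariants of $Z=X\#_VY$ whose constraints come from the singular space $X\cup_VY$. We remove that restriction, for all closed symplectic manifolds and in all genera. Curves in the neck define a differential on the space of contact conditions, the two sides define a cycle and a cocycle, and their pairing is the invariant of $Z$. The ordinary relative invariants are not enough: we give two sums with smoothly isotopic gluing maps and different Gromov-Witten invariants.
\end{abstract}

\bigskip

A symplectic sum $Z=X\#_VY$ is made by deleting a codimension two symplectic submanifold $V$ from two closed symplectic manifolds and joining the complements by a neck $\R\times S$, where $S$ is a circle bundle over $V$. When the neck is stretched, holomorphic curves in $Z$ break into curves in $X$ and curves in $Y$. Ionel and Parker \cite{ip2} turned this picture into the formula
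\begin{equation}\label{ipformula}
TW_Z(\al)\ =\ TW^V_X(\al_X)*S_V*TW^V_Y(\al_Y).
\end{equation}
Here $TW$ is the generating series of Gromov-Witten invariants with possibly disconnected domains, $*$ matches the contact conditions along $V$, and $S_V$ is a contribution from the neck. Their theorem has one hypothesis: $\al$ must \emph{separate}, which means that it is pulled back from $X\cup_VY$. This excludes the class $d\theta$ on a torus cut along its meridians, and it excludes every degree two class that detects a rim torus. Our purpose is to remove the hypothesis.

The difficulty is easy to locate. Compactify the space of curves in $X\setminus V$ by adding curves with components in the neck, taken up to translation. The added locus has real codimension one. For a separating constraint it contributes nothing, because the neck components can be rotated around the fibers of $S$. A constraint that passes through the neck breaks this symmetry. The count of curves in $X$ then has boundary terms, and it is not an invariant.

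We keep the boundary terms. Let $\bV$ be the space of unordered tuples of points of $V$ with multiplicities. Integration over curves in the neck gives an operator $H$ on the differential forms on $\bV$, and $(d+H)^2=0$. Curves in $X$ give a $(d+H)$-closed form, and curves in $Y$ give a functional that vanishes on $(d+H)$-exact forms. Hodge theory moves all of this to a module $\bF$ of power series with coefficients in the cohomology of $\bV$, which is the usual space of contact conditions.

These identities hold between forms, so the perturbations used for different moduli spaces must agree exactly along their boundaries. We arrange that in three steps. In Section 3 we analyze holomorphic maps near an ordinary node. No separate analysis is needed along $V$, because multiplication by $z^s$ turns a contact of order $s$ into an ordinary node. In Section 4 we perturb each moduli space independently. We then attach collars on which an explicit formula interpolates to the product perturbation, and in Section 5 we identify the boundaries. The result is the following theorem, whose terms are defined in Sections 1 and 4. A \emph{neck datum} is a choice of almost complex structure and perturbations on $\R\times S$, made without reference to $X$ or $Y$.

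\bigskip
\noindent{\bf Sum Theorem}\ \ {\em Fix the neck, a constraint $\al_S$ on $S$, and a neck datum. These determine an operator $Q$ on $\bF$ with $Q^2=0$ and the following properties.
\begin{enumerate}
\item[(a)] Each pair $(X,V)$ with an extension $\al_X$ of $\al_S$ has a relative invariant $TW^V_X(\al_X)$ in the homology $H(\bF,Q)$. Each pair $(Y,V)$ with an extension $\al_Y$ has a relative invariant $TW^V_Y(\al_Y)$, which is a linear functional on $H(\bF,Q)$. Neither depends on the choices made on $X$ or $Y$.
\item[(b)] For every symplectic sum $Z=X\#_VY$, with $\al$ obtained by gluing $\al_X$ and $\al_Y$, these pair to give
\begin{equation}\label{main}
TW_Z(\al)\ =\ TW_X^V(\al_X)*TW_Y^V(\al_Y).
\end{equation}
\item[(c)] A change of neck datum changes $H(\bF,Q)$ by an isomorphism that is independent of $X$ and $Y$ and preserves their relative invariants.
\item[(d)] If the forms in $\al_S$ are pulled back from $V$, then $Q=0$ and the relative invariants are the usual integrals over spaces of relative stable maps.
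\end{enumerate}}

Every list of classes in $H^*(Z;\R)$ is obtained by gluing as in (b). Our constraints also include a character of $H_2(Z;\Z)$, so (\ref{main}) determines the invariants in each individual homology class. There is no positivity assumption. Part (d) recovers (\ref{ipformula}), with $S_V$ acting as the identity. Constraints on the domain are added in Remark \ref{domain}.

One would prefer a formula involving only the ordinary relative invariants and the topology of the sum. Section 7 shows that there is none.

\bigskip
\noindent{\bf Theorem \ref{nogo}}\ \ {\em There are pairs $(X,V)$ and $(Y,V)$ and two smoothly isotopic symplectic gluing maps for which the two sums have different genus zero Gromov-Witten invariants.}
\bigskip

For separating constraints, sum formulas were also obtained by Li and Ruan \cite{lr}, J.~Li \cite{li} and B.~Parker \cite{p}. Section 13 of \cite{ip2} proposes an extension to general constraints in which the relative counts depend on chambers. Tehrani and Zinger \cite{tz1} dispute that proposal and show that $S_V$ has no effect; in \cite{tz2} they study the refinement by rim tori. For projective degenerations, Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{abpz} and Maulik and Ranganathan \cite{mr} reach non-separating classes through monodromy arguments that are not available for general symplectic sums.

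The algebra in our theorem is modeled on the composition formula of symplectic field theory, proposed by Eliashberg, Givental and Hofer \cite{egh}; Katz \cite{k} has an algebraic version of the neck operator. The closest earlier work is Ishikawa's construction \cite{i} of symplectic field theory for contact manifolds, including the Morse-Bott case. A neck can be of contact type only when $[\w_V]$ is proportional to the Euler class of $S$ on each component. That excludes, for instance, all fiber sums in dimension four or more.

Several of our tools are borrowed. Stabilizing divisors come from \cite{fo,pa}, and continuous families of perturbations and outer collars from \cite{fooo1} (compare also \cite{hh}). Smoothness is deduced from exponential decay as in \cite{fooo2}, and nodes are described by boundary values as in \cite{rrs}. We take the compactness theorem and the standard linear theory of Cauchy-Riemann operators from the literature. No earlier sum formula is used.

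\bigskip
\noindent{\bf\Large Contents}
\medskip

\noindent{\small\begin{tabular}{ll}
1.\ Symplectic Sums and Constraints\qquad\qquad & 5.\ The Collared Moduli Spaces\\
2.\ Limits of Stable Maps & 6.\ The Sum Formula\\
3.\ Estimates at the Nodes & 7.\ Dependence on the Gluing Map\\
4.\ Perturbations &
\end{tabular}}

\section{Symplectic Sums and Constraints}

Fix a closed symplectic manifold $(V,\w_V)$, not necessarily connected, and a hermitian line bundle $\pi:N\to V$ with unit circle bundle $S$. The \emph{neck} is $W=N\setminus V\cong\R\times S$, with coordinate $r=\log|\cdot|$ on the first factor. Multiplication by positive reals is called \emph{translation}, and multiplication by unit complex numbers is called \emph{rotation}. A tame $J_V$ and a unitary connection determine a $\C^*$-invariant almost complex structure $J$ on $W$. If $u$ is a $J$-holomorphic curve in $W$ and $g$ is a holomorphic function without zeros, then $gu$ is again $J$-holomorphic.

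Let $X$ and $Y$ be closed symplectic manifolds containing $V$, with normal bundles $N^{-1}$ and $N$ and with fixed symplectic tubular neighborhoods. Then $X^\circ=X\setminus V$ has the end $\{r\gg0\}\subset W$, and $Y^\circ=Y\setminus V$ has the end $\{r\ll0\}$. We use tame almost complex structures that equal $J$ far out on the ends. These exist, and any two are joined by a path.

For large $L$, let $Z_L$ be obtained by truncating the ends and identifying $y\in Y^\circ$ with $e^Ly\in X^\circ$. This is the fiber over $e^{-L}$ of the symplectic family $\mathcal Z$ with central fiber $X\cup_VY$ (\cite{ip2}, Section 2; see also \cite{tz1}). Fix $L_0$ so that the induced almost complex structure on $Z_L$ is tame for $L\ge L_0$. Topologically each $Z_L$ is $Z=\hat X\cup_S\hat Y$, where $\hat X=X^\circ\cup S$ and $\hat Y=Y^\circ\cup S$.

\begin{defn}
A \emph{constraint} $\al_S$ on $S$ is a list $\al_1,\dots,\al_n$ of closed homogeneous forms together with a $U(1)$-valued singular $2$-cocycle $c$. An \emph{extension} $\al_X$ consists of closed forms on $X^\circ$ that equal the pullbacks of the $\al_i$ far out on the end, and a cocycle on $\hat X$ that extends $c$. Two extensions are \emph{equivalent} if they differ by derivatives of compactly supported forms and by a relative coboundary. Extensions to $Y$ are defined in the same way.
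\end{defn}

Extensions to $X$ and $Y$ glue to give classes $\al_i\in H^*(Z;\R)$ and a character $c$ of $H_2(Z;\Z)$. We denote this collection by $\al$. Every collection whose restriction to $S$ is cohomologous to $\al_S$ arises in this way. Indeed, near $S$ a representative of $\al_i$ differs from the prescribed form by some $d\gamma$, and we subtract the derivative of a cutoff of $\gamma$. The argument for cocycles is the same.

Introduce supercommuting variables $\tau_i$, with the parity of $\al_i$ and with $\tau_i^2=0$, and set
\begin{equation}\label{TWZ}
TW_Z(\al)\ =\ \sum_{A,\chi}\ \sum_{I\subset\{1,\dots,n\}}c(A)\;TW_{Z,A,\chi}\Big(\prod_{i\in I}\al_i\tau_i\Big)\;q^{\w(A)}\la^{-\chi}.
\end{equation}
Here $TW_{Z,A,\chi}$ counts possibly disconnected curves of Euler characteristic $\chi$ in the class $A$. Only finitely many $A$ contribute to each coefficient, so varying $c$ recovers each term separately. The series lies in the ring $\Lambda$ of series in the monomials $q^a\la^k\tau_I$ such that, for each $a_0$, the terms with $a\le a_0$ have finitely many values of $a$ and have $k$ bounded below.

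For a partition $s=(s_1,\dots,s_\ell)$, possibly empty, write $|s|=\prod s_i$ and let $V_s$ be the orbifold $V^\ell/\Aut(s)$. Put $\bV=\bigsqcup_sV_s$. On each fiber $S_v$ of $S$, the $1$-cochains $b$ with $\delta b=c$, modulo coboundaries, form a torsor over $H^1(S_v;U(1))=U(1)$. They are the unit vectors of a flat line bundle $\L_0\to V$. Let $\L\to\bV$ be the flat bundle whose restriction to $V_s$ is $\L_0^{s_1}\boxtimes\dots\boxtimes\L_0^{s_\ell}$. Finally, let
\[
\F\quad\mbox{and}\quad\bF
\]
be the right $\Lambda$-modules of series as above with coefficients in $\Omega^*(\bV;\L)$ and in $H^*(\bV;\L)$, where for $a\le a_0$ only finitely many $s$ may occur.

\medskip\noindent{\bf Convention.} Our perturbations have a size $\ep>0$. Each coefficient of each identity below involves finitely many moduli spaces and holds for all sufficiently small $\ep$. Accordingly, all coefficients are regarded as germs at $\ep=0^+$ of functions of $\ep$. Those of (\ref{TWZ}) are constant, and any finite set of them can be computed with one small value of $\ep$.

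\section{Limits of Stable Maps}

A \emph{level} is a map $u$ into $X^\circ$, $W$ or $Y^\circ$ from a nodal curve, possibly disconnected or empty. The curve has marked points with distinct labels in $\{1,\dots,n\}$ and has unlabeled positive and negative punctures. The map is smooth on each component and is $J$-holomorphic near the nodes and punctures. In coordinates $z$ at a positive puncture and $w$ at a negative one, we require
\begin{equation}\label{renorm}
u=z^{-s}h(z)\qquad\mbox{and}\qquad u=w^{s}h'(w),
\end{equation}
where $s\ge1$ and the \emph{renormalized maps} $h$ and $h'$ extend over the origin as maps into $W$. Thus each puncture has a multiplicity and a limit point in $V$. Levels in $X^\circ$ have only positive punctures, and levels in $Y^\circ$ only negative ones. A \emph{trivial cylinder} is a component $w\mapsto w^sx$, with $x\in W$ constant, that has no marked points or nodes.

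\begin{defn}
A \emph{building} is a chain of levels with disjoint sets of labels. All of them lie in $W$, except that the first may lie in $X^\circ$ and the last in $Y^\circ$. At each \emph{gap} between consecutive levels, the positive punctures on the left are paired with the negative punctures on the right, preserving multiplicities and limit points. For each pair we have $h'(0)=\kappa h(0)$ with $\kappa\in\C^*$. The pair is \emph{decorated} by a choice of argument for the smoothing parameter $\mu=zw$ such that $\kappa\mu^s>0$. A map from a closed nodal curve into $Z_L$, with $L\ge L_0$, is also a building, with one level.
\end{defn}

A pair of multiplicity $s$ has $s$ decorations. Isomorphisms of buildings are isomorphisms of the decorated domains combined with translations of the levels in $W$. All buildings are assumed \emph{stable}. This means that each component with unstable domain has positive area or is a trivial cylinder, and that each level in $W$ has a component other than a trivial cylinder. Area in $W$ is measured with $\pi^*\w_V$.

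A building has \emph{kind} $X$ or $Y$ if it has a level in that space but not in the other. It has kind $W$ if all of its levels lie in $W$, and kind $Z$ otherwise. The unpaired punctures define evaluation maps $\ev_-$ and $\ev_+$ to $\bV$. The \emph{type} $\G$ of a building records its kind, its area $a$, its set $I$ of labels, the partitions $s_\pm$ of the unpaired punctures, and the number $k=-\chi$ of the smoothed punctured domain. Types compose when the partitions match, and then $a$, $k$ and $I$ add.

The \emph{collapsed map} $\bar u$ is the stable map into $X$, $V$, $Y$ or $\mathcal Z$ obtained by projecting the levels in $W$ to $V$, filling in the punctures, and contracting the trivial cylinders. Connected components made only of trivial cylinders are discarded.

We use the usual Gromov topology. Thus $v\to u$ if, after adding stabilizing points, the following hold. The domains converge, and the arguments of the smoothing parameters converge to the decorations. The projections to $X$, $V$, $Y$ or $\mathcal Z$ converge uniformly. After one translation for each level, the maps converge in $C^\infty$ away from the nodes and punctures, and consecutive translations move infinitely far apart. As for stable maps, limits are unique.

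\begin{theorem}[Compactness]\label{compact}
The space $\ov\M_\G$ of $J$-holomorphic buildings of type $\G$ is compact. So is the corresponding space for a compact family of almost complex structures.
\end{theorem}

This is the compactness theorem of symplectic field theory for the stable Hamiltonian manifold $S$ (\cite{behwz}, Section 10). In the setting of symplectic sums see \cite{lr,ip1,tz1}, where one also divides by rotations and forgets the decorations.

Call a type \emph{effective} if it is a composite of types of holomorphic buildings.

\begin{lemma}\label{finite}
Fix $a_0$ and $s_-$. Among the effective types of area at most $a_0$, only finitely many values of $a$ and $s_+$ occur. There is a constant $C$ such that any such type with $m$ factors of kind $W$ has $k\ge m-C$. Hence each type has finitely many factorizations into effective types.
\end{lemma}
\pf The area of a holomorphic curve bounds the integral of every $2$-form over it, so finitely many homology classes occur in $X$, $V$ and $Y$. Positive areas are at least some $\hbar>0$. The total multiplicity is the intersection number with $V$ for a level in $X^\circ$, and across a level in $W$ it changes by the degree of $N$. This proves the first statement.

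A connected component of a level has $k\ge-2$. If it has area zero, it is either a trivial cylinder or has $k+|I|\ge1$. At most $a_0/\hbar$ components have positive area, so $k+n\ge m-3a_0/\hbar$. In a factorization of a given type, $m$ is therefore bounded, and the $k$ of each factor is bounded below and hence above. \qed

We next define the integrand. Compactify the domain of a building by circles at the punctures, and glue the paired circles using the decorations. The resulting surface $\hat C$ maps continuously to $\hat X$, $S$, $\hat Y$ or $Z$, and its boundary covers fibers of $S$. Choose cochains $b$ on those fibers as in Section 1 and form $c(\hat C)\,b(\partial\hat C)^{-1}\in U(1)$. Changing $b$ by $g\in U(1)$ at a puncture of multiplicity $s$ multiplies this number by $g^{\mp s}$. It therefore defines a homomorphism $\mathrm{hol}:\ev_-^*\L\to\ev_+^*\L$, which is parallel because $c$ is a cocycle. Set
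\begin{equation}\label{Theta}
\Theta\ =\ \mathrm{hol}\cdot q^a\la^k\prod_{i\in I}\ev_i^*\al_i\,\tau_i ,
\end{equation}
where $\ev_i$ is evaluation at the $i$th marked point. Translations do not affect $\ev_i^*\al_i$. On any smooth family of buildings $\Theta$ is closed and even, and it is multiplicative when a building is cut at a gap.

\section{Estimates at the Nodes}

Let $A_\mu=\{zw=\mu,\ |z|\le1,\ |w|\le1\}$ and fix a Sobolev index $l\ge3$. For a map $h:A_\mu\to\C^d$, let $Ph$ consist of the Fourier modes $z^j$, $j\ge0$, on $|z|=1$ and the modes $w^j$, $j>0$, on $|w|=1$. It lies in a Hilbert space $\mathcal H\subset H^{l-1/2}$ that does not depend on $\mu$. We give $A_\mu$ the cylindrical metric.

\begin{lemma}\label{neck}
Let $J$ be an almost complex structure on $\C^d$ with $J(0)=i$. For all small $\mu$, including $0$, and all $\zeta$ in a small ball in $\mathcal H$, there is a $J$-holomorphic map $h_{\mu,\zeta}$ on $A_\mu$ with $Ph_{\mu,\zeta}=\zeta$ and $|h_{\mu,\zeta}|\le C\|\zeta\|$. It has the following properties.
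\begin{enumerate}
\item[(a)] It is the only solution with $Ph=\zeta$ for which $J(h)-i$ is $C^l$-small.
\item[(b)] Its restriction to any fixed collar of $\partial A_\mu$, as an element of $H^l$, is smooth in $(\mu,\zeta)$ for $\mu\ne0$. The restriction and its $\zeta$-derivatives are continuous at $\mu=0$. Every derivative in $(\log\mu,\zeta)$ that involves $\log\mu$ is $O(|\mu|^{1/8})$.
\end{enumerate}
\end{lemma}
\pf Write $|\mu|=e^{-2T}$ and $z=e^{-(T+t+i\theta)}$, so that $A_\mu=[-T,T]\times S^1$. For $\delta=\frac14$ or $\frac12$ we use Sobolev norms with the weight $e^{\delta(T-|t|)}$. The norm $\|h\|_\delta$ of a map is $|h_0|$ plus the weighted $H^l$ norm of $h-h_0$, where $h_0$ is the average over $t=0$. When $\mu=0$ the weights are $|z|^{-\delta}$ and $|w|^{-\delta}$, and $h_0$ is the value at the node.

The operator $(\partial_t+i\partial_\theta,P)$ has an inverse that is bounded independently of $\mu$. For the Fourier mode $j\neq0$, the inverse is convolution with $e^{-|j||t|}$ starting from the end where that mode is prescribed, and this is bounded because $\delta<1$. For the zero mode we integrate outward from $t=0$, which is bounded because $\delta>0$, and then solve for $h_0$.

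Put $F(h)=\partial_th+J(h)\partial_\theta h$. The weight is at least one and is carried by $\partial_\theta h$, so all derivatives of $F$ are bounded near $0$, uniformly in $\mu$. By the inverse function theorem, $(F,P)$ has a local inverse on a ball of fixed radius, with uniformly bounded derivatives, for both values of $\delta$. Set $h_{\mu,\zeta}=(F,P)^{-1}(0,\zeta)$. A solution as in (a) satisfies a linear equation whose operator is a small perturbation of $(\partial_t+i\partial_\theta,P)$. Hence $\|h\|_\delta\le C\|\zeta\|$, so $h$ lies in the ball of uniqueness. This proves (a).

Now fix $\mu_0\ne0$ and let $\sigma=\log(\mu/\mu_0)$ vary in a small disk of fixed radius. Identify $A_\mu$ with $A_{\mu_0}$ by a diffeomorphism that preserves $z$ for $t\le-1$ and preserves $w$ for $t\ge1$. The equation becomes $F(h)+R(\sigma,h)=0$, where $R$ is supported in $|t|\le1$, is linear in $dh$, and vanishes at $\sigma=0$. By the implicit function theorem with $\delta=\frac12$, all derivatives of the solution $h(\sigma,\zeta)$ are uniformly bounded in that norm. The same is then true of $y=R(\sigma,h(\sigma,\zeta))$.

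Because $y$ is supported in $|t|\le1$, it and all its derivatives are $O(e^{-T/4})$ in the norm with $\delta=\frac14$. Differentiating $h=(F,P)^{-1}(-y,\zeta)$ in that norm gives the estimate in (b). Integrating the estimate shows that the restrictions converge, together with their $\zeta$-derivatives, as $\mu\to0$. By the uniform bound on $\|h\|_\delta$, the limit is a small solution on $A_0$, so it is $h_{0,\zeta}$. \qed

We record two consequences. First, the linearization of $(F,P)$ is invertible. So the linearized Cauchy-Riemann operator on a closed curve has the same kernel and cokernel as a boundary value problem on the complement of the annuli. The boundary condition is the tangent space to the family $\zeta\mapsto h_{\mu,\zeta}$, and it is continuous at $\mu=0$.

Second, the dependence on $\mu$ is smooth in suitable coordinates. For a node inside a level we use
\begin{equation}\label{muhat}
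\hat\mu=\frac{\mu}{|\mu|\,\log\log(1/|\mu|)}.
\end{equation}
For a gap we use a real parameter $\rho$. At each pair of punctures in the gap we set
\begin{equation}\label{match}
\kappa\mu^s=e^{-L(\rho)},\qquad\mbox{where } L(\rho)=e^{1/\rho}\mbox{ for }\rho>0\mbox{ and } L(\rho)=\infty\mbox{ for }\rho\le0,
\end{equation}
and take the root $\mu$ whose argument is near the decoration. This is the relation $ab\mu^s=\la$ of \cite{ip2}. The derivatives of $\log\mu$ with respect to $\hat\mu$, or to $(\rho,\kappa)$, grow at most like powers of $|\log|\mu||$. Hence the restrictions in Lemma \ref{neck}b are smooth functions of $(\hat\mu,\zeta)$, or of $(\rho,\kappa,\zeta)$, across $\hat\mu=0$ and $\rho=0$. So is $\mu$ itself.

These coordinates are insensitive to choices. Adding a smooth function $f$ to $L$ replaces $\rho>0$ by $\rho/(1+\rho\log(1+fe^{-1/\rho}))$, which agrees with $\rho$ to infinite order at $0$. By the same computation, multiplying $\mu$ by a smooth function without zeros changes $\hat\mu$ smoothly.

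\section{Perturbations}

Call a vector field or a submanifold \emph{cylindrical} if it is given on $W$ and on whichever of $X^\circ$ and $Y^\circ$ are present, is $\C^*$-invariant on $W$, and agrees with that invariant object far out on the ends. It then makes sense on $Z_L$ for large $L$. Near a curve in a fixed $Z_L$ we allow arbitrary objects on $Z_L$, transported to the nearby fibers.

A \emph{datum} centered at a holomorphic building $u$ has four parts.
\begin{enumerate}
\item A finite union $\Delta$ of cylindrical codimension two submanifolds with boundary. The map $\bar u$ meets $\Delta$ transversally, away from $\partial\Delta$ and from the special points, and the intersection points stabilize its domain.
\item The local universal family $\mathcal C\to B$ of the stabilized curve, with the new points unordered. If $\bar v$ is close to $\bar u$, then $\Delta$ also stabilizes its domain. An isomorphism of that curve with a fiber of $\mathcal C$ is called a \emph{marking} of $v$. The markings form a torsor over the automorphism group $G$ of the central fiber.
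\item A finite dimensional, $G$-invariant complex vector space $E$ of sums of tensors $\gamma\otimes\xi$. Here $\gamma$ is a fiberwise $(0,1)$-form on $\mathcal C$ supported away from the nodes and punctures, and $\xi$ is a cylindrical vector field. We require $E$ to be a direct sum of subspaces, each supported near one component of the central fiber. A marking turns $e\in E$ into a $(0,1)$-form $e|_v$ along $v$, which vanishes on trivial cylinders.
\item A cutoff function $\beta\ge0$ with $\beta(u)>0$. It depends only on $\bar v$ and is supported where markings are defined.
\end{enumerate}

To construct $\beta$, embed the target of $\bar u$ in a euclidean space. Choose a compact subsurface $\Sigma_0$ that meets every component and avoids the nodes and punctures, and trivialize $\mathcal C$ near it. For a marking over $x\in B$ form $|x|^2+\int_{\Sigma_0}|\bar v-\bar u|^2$, and let $f$ be the product of these numbers over all markings. By unique continuation, $\bar u$ is the only nearby holomorphic stable map with $f=0$. A bump function of $f$ with small support, extended by zero, is therefore continuous on a neighborhood of $\ov\M_\G$. We take this as $\beta$.

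For a holomorphic level, extend the pullback of the tangent bundle over the punctures using (\ref{renorm}). Let $D$ be the linearized operator acting on sections that vanish at the positive punctures. A datum is \emph{regular} at a holomorphic building if, for each marking and each level, the summands of $E$ supported on that level map onto the cokernel of $D$.

\begin{lemma}\label{data}
Every $u\in\ov\M_\G$ is the center of a datum that is regular wherever $\beta>0$.
\end{lemma}
\pf A component in $W$ with unstable domain is either a trivial cylinder or has nonconstant projection to $V$. So we can build $\Delta$ from small disks in general position in $X^\circ$, $Y^\circ$ and $V$.

On each component other than a trivial cylinder, restrict the linearized operator to the sections that vanish at all special points. By unique continuation for the adjoint, finitely many tensors $\gamma\otimes\xi$ span the cokernel. Let $E$ be spanned by these and their $G$-translates. On a trivial cylinder $D$ is already onto, since it is $\ov\partial$ on a trivial bundle over $\P^1$ with one vanishing condition.

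The datum is thus regular at $u$. It is also regular at every holomorphic building with the same collapsed map. Indeed, the components of such a building differ from those of $u$ by meromorphic factors, and these do not change the operators.

Regularity is an open condition. To see this, choose any set of gaps, and at those gaps replace the vanishing condition by the condition that the values at paired punctures agree. Solving one level at a time from right to left shows that the operator, together with $E$, is still onto. By the first consequence of Lemma \ref{neck}, it stays onto when these gaps and any of the nodes are smoothed. Theorem \ref{compact} now allows us to shrink the support of $\beta$ as required. \qed

A \emph{perturbation} for the type $\G$ is a finite set of data, each regular where $\beta>0$, such that the sets $\{\beta>0\}$ cover $\ov\M_\G$. It includes a compactly supported smooth probability density on each space $E$. With $E_\G$ the direct sum of these spaces, it defines the multivalued term
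\[
\nu_\G(v,e)=\sum_{\rm data}\beta(v)\,e|_v,\qquad e\in E_\G,
\]
which has one value for each choice of markings.

\begin{defn}
A \emph{neck datum} consists of $J_V$, a connection on $N$, a metric on $V$, and a perturbation for every type of kind $W$.
\end{defn}

Fix a neck datum. Then choose perturbations for the types of kind $X$, for those of kind $Y$, and for those of kind $Z$. We impose no compatibility on these choices. The collars will supply it.

A \emph{collared building} is a building with a number $\rho_j\in[-1,0]$ attached to each gap, where gap $j$ follows level $j$. A gap that forms in a limit has $\rho_j=0$. Fix a smooth function $t:\R\to[0,1]$ with $t(-1)=1$ and $t(\rho)=0$ for $\rho\ge-\frac12$. Put $t_j=t(\rho_j)$, and put $t_j=1$ at the two ends of the building.

Levels $i$ through $j$ of a collared building $v$ form a building $v_{ij}$ of some type $\G_{ij}$. Its \emph{position} is the triple consisting of $\G_{ij}$ and the types of the parts before and after it. By stability, different intervals have different positions. Let $\bE_\G$ be the direct sum of the spaces $E_{\G_2}$ over all factorizations $\G=\G_1\G_2\G_3$ into effective types, where $\G_1$ and $\G_3$ may be absent. This is finite dimensional by Lemma \ref{finite}. For $e\in\bE_\G$, let $e_{ij}$ be the component at the position of $v_{ij}$. Our equation is
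\begin{equation}\label{eq}
\ov\partial_Jv\ =\ \sum_{i\le j}w_{ij}\;\nu_{\G_{ij}}(v_{ij},e_{ij}),\qquad w_{ij}=t_{i-1}\,t_j\prod_{i\le p<j}(1-t_p).
\end{equation}
The weights have three properties.
\begin{enumerate}
\item[(W1)] If $t_p=0$, the equation treats levels $p$ and $p+1$ as a single level.
\item[(W2)] If $t_p=1$, it splits into the equations for the two sides of gap $p$, and these use disjoint sets of components of $e$.
\item[(W3)] Cutting at the gaps where $t_p\ge\frac12$ divides the building into intervals of positive weight.
\end{enumerate}
Let $\M_\G$ be the germ, along the compact set $\{e=0\}$, of the space of pairs $(v,e)$ that solve (\ref{eq}) for some choice of markings. In kinds $W$ and $X$ this space does not involve $Y$, and in kinds $W$ and $Y$ it does not involve $X$.

\section{The Collared Moduli Spaces}

\begin{prop}\label{local}
Near a point $(u,0)$, the space $\M_\G$ is the quotient by the finite group $\Aut(u)$ of a finite union of \emph{branches}, one for each choice of markings. Each branch is canonically an oriented smooth manifold with corners, on which $e$, $\ev_\pm$ and $\Theta$ are smooth. The $\rho_j$ extend to smooth functions that are positive where the gap is smoothed, and $(\rho,\ev_+)$ is a submersion. The boundary faces are the sets $\{\rho_j=-1\}$, together with $\{L=L_0\}$ in kind $Z$.
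\end{prop}
\pf We first fix the gauge. Stabilize the domain of $u$ by auxiliary points constrained to codimension two slices. On components in $W$ other than trivial cylinders, take the slices to be translation invariant. In each level in $W$, fix the translation by prescribing $r$ at one point of such a component. As usual, each nearby building then has $|\Aut(u)|$ presentations. Fix a choice of markings for those data whose cutoff has some $u_{ij}$ in its support.

Let $\Sigma$ be the complement of small coordinate disks around the nodes and the paired punctures. Choose the disks so small that they miss the supports of the perturbations, the sets $\Sigma_0$ and the preimages of the $\Delta$, and so that Lemma \ref{neck} applies on them. At a pair of punctures we apply that lemma to the renormalized map. The chart on $W$ consists of coordinates on $V$ and the logarithm of a fiber coordinate, so that $J$ depends only on the point of $V$.

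The unknowns are:
\begin{itemize}
\item a map of class $H^l$ on $\Sigma$, renormalized near the unpaired punctures;
\item the moduli of the components of the domain, and the parameters $\hat\mu$ of the nodes;
\item a number $\kappa$ for each pair of punctures, the numbers $\rho_j$, and the vector $e$.
\end{itemize}
If $u$ lies in some $Z_L$, then $L$ is an unknown as well. We impose the gauge conditions and equation (\ref{eq}) on $\Sigma$. At each node we require the boundary values to be those of some $h_{\mu,\zeta}$. At each pair of punctures we require the same of $(h,\kappa^{-1}h')$, with $\mu$ given by (\ref{match}).

If $\rho_j\le0$, the last condition says that the two levels match along $V$. If $\rho_j>0$, the holomorphic map $z^{-s}h_{\mu,\zeta}$ on $A_\mu$ agrees with level $j$ on $|z|=1$. On $|w|=1$ it equals
\[
\mu^{-s}w^s\kappa^{-1}h'=e^{L_j}w^sh',\qquad L_j=L(\rho_j),
\]
which is the translate of level $j+1$. So the two levels glue, and by (W1) we obtain a solution of (\ref{eq}). In kind $Z$, when all $\rho_j>0$, it is a curve in $Z_L$ with $L=\sum L_j$.

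Conversely, let $v$ be a solution near $u$. The gauge conditions determine the $L_j$ and the parameters $\mu$, and (\ref{match}) defines $\kappa$ at the smoothed gaps. On the corresponding annulus $h=z^sv$ is holomorphic. Its projection to $V$ has small image, so $J(h)-i$ is $C^l$-small by interior estimates. The data $Ph$ do not involve the zero mode on $|w|=1$, so they are close to the data of $u$. By Lemma \ref{neck}a we have $h=h_{\mu,Ph}$, and Lemma \ref{neck}b then shows that $\kappa$ is close to its value at $u$. The other nodes are treated in the same way. Thus the boundary value problem describes all nearby solutions.

By Section 3 this is a Fredholm problem of class $C^{l-2}$. Derivatives are lost only in locating the intersections with the $\Delta$. Consider its linearization at $(u,0)$ with $\rho$, or $L$, held fixed. Since $e=0$, the right side of (\ref{eq}) contributes only its derivative in $e$. By (W3) and regularity, each level has its own subspace of $\bE_\G$ that affects no other level and maps onto the cokernel of $D$. So we can prescribe the variation of $\ev_+$ and solve the linearized equation level by level from right to left. The gauge conditions can be restored afterwards by reparametrization and translation.

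The implicit function theorem now gives a $C^{l-2}$ manifold on which $(\rho,\ev_+)$, or $L$, is a submersion. The finite dimensional unknowns and the values of the map at points away from the nodes are $C^{l-2}$ functions, and finitely many of them form local coordinates. The same description holds at every nearby solution and for every $l$, so these coordinates define a smooth structure.

A change of gauge or of center reparametrizes the domain in a way that depends smoothly on the solution. It multiplies each $\mu$ by a smooth function without zeros and adds a smooth function to each $L_j$. By the end of Section 3 it is a smooth change of coordinates. The form $\Theta$ is smooth because it is unaffected by translating a level.

It remains to orient the branch. Fix $\rho$ and drop the conditions that fix the translations. Up to compact terms, the linearization is then a real Cauchy-Riemann operator with complex parameter spaces and complex matching conditions. The solution space therefore has the canonical orientation, which is compatible with smoothing nodes and with fiber products (\cite{fo}, Section 16).

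In that description each level in $W$ is located by a translation parameter. In the branch it is located by its distance along the neck, which is a linear function of the $L_j$. We orient the branch by letting these distances replace the translation parameters, reading $dL_j$ as $-d\rho_j$. In kind $W$ this orients $\R\times\M_\G$, where $\R$ is the overall translation. In kind $Z$ we put $dL$ in front. The rule is consistent with smoothing gaps, because translating a level changes its distance by the same amount. \qed

The branches have even dimension in kinds $X$ and $Y$, and odd dimension in kinds $W$ and $Z$.

We now define integration. By Proposition \ref{local} the solution space is locally compact, so $\{e=0\}$ has a compact neighborhood. On the frontier of that neighborhood $|e|$ is bounded below. Hence the part of it where $|e|$ is small is compact and does not depend on the neighborhood. Let $\mathrm{vol}_\ep$ be the product of the chosen densities on $\bE_\G$, with supports rescaled by $\ep$. It is a closed form of even degree and total integral one. For a form $\gamma$ supported in one chart, put
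\begin{equation}\label{int}
\int_{\M_\G}\gamma\ =\ \frac1{|\Aut(u)|}\ \mathop{\rm average}_{{\rm branches}\ \mathcal B}\ \int_{\mathcal B}e^*\mathrm{vol}_\ep\wedge\gamma .
\end{equation}
These local definitions agree on overlaps, because a datum whose cutoff vanishes only repeats each branch the same number of times.

In general we use a partition of unity that is smooth on all branches. One is obtained from bump functions of the squared distance to $(u,0)$ in the unknowns above, using the $L^2$ norm on $\Sigma$ and symmetrizing over $\Aut(u)$. Stokes' theorem holds because it holds on each branch. Likewise, integration along the fibers of the submersion $\ev_+$ produces smooth forms.

For the closed manifold $Z_{L_0}$, formula (\ref{int}) is the definition of Gromov-Witten invariants by a continuous family of multisections \cite{fo,fooo1}, and it is the definition we use. It is independent of all choices by Stokes' theorem. Thus $TW_Z(\al)$ is the integral of $\Theta$ over the space $\M(Z_{L_0})=\{L=L_0\}$.

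Write $\M_X$, $\M_W$, $\M_Y$ and $\M_Z$ for the unions over all types of each kind. Let $\M'\circ\M''$ be the fiber product of $\ev_+$ and $\ev_-$, with the part over $V_s$ counted $|s|$ times.

\begin{prop}\label{boundary}
For the purposes of integration, and with orientations,
\begin{align*}
\partial\M_X&=\M_X\circ\M_W, & \partial\M_W&=-\M_W\circ\M_W,\\
\partial\M_Y&=-\M_W\circ\M_Y, & \partial\M_Z&=\M_X\circ\M_Y-\M(Z_{L_0}).
\end{align*}
\end{prop}
\pf A building with a distinguished gap is the same thing as two buildings, a pairing of their punctures, and a decoration. The first three form a point of the orbifold fiber product over $V_s$, and there are $|s|$ decorations.

On the face $\rho_j=-1$ the equation splits by (W2). The components of $e$ that belong to neither side do not appear in the equation, and their densities integrate to one. The unused markings repeat each product of branches equally often. The smooth structures agree because both are defined by the same coordinates. Finally, both spaces are germs along the same compact set, so the domains of integration agree for small $\ep$.

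For the signs it suffices to consider points with one gap, where the outward direction is that of increasing $L_1$. The space of unnormalized curves in $W$ is $\R\times\M_W$. In kind $X$ the outward direction moves that level to the right, and in kind $Y$ it moves it to the left. Since $\M_X$ and $\M_Y$ are even dimensional, the signs are $+$ and $-$. In kind $Z$ we have $L=L_1$, which gives the last formula. In kind $W$, with translation parameters $x'$ and $x''$,
\[
\R_{x'}\times\M'\times\R_{x''}\times\M''=-\,\R_{x'}\times\R_{x''-x'}\times\M'\times\M''
\]
because $\M'$ is odd dimensional. Since $x''-x'=L_1$, the sign is $-$. \qed

\section{The Sum Formula}

Let $\ev_!$ denote integration along the fibers of $\ev_+$, multiplied by $|s|$ over $V_s$. We orient the fiber first, so that $\ev_!(\gamma\wedge\ev_+^*\eta)=\ev_!\gamma\wedge\eta$. With $f$ the fiber dimension, Stokes' theorem reads
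\begin{equation}\label{stokes}
\ev_!\,d\gamma-(-1)^f d\,\ev_!\gamma=\ev_!(\gamma|_{\partial}).
\end{equation}
Define an operator $H$ on $\F$, an element $\phi_X\in\F$ and a functional $\Phi_Y:\F\to\Lambda$ by
\[
H\eta=\ev_!\big(\Theta\wedge\ev_-^*\eta\,\big|_{\M_W}\big),\qquad
\phi_X=\ev_!\big(\Theta|_{\M_X}\big),\qquad
\Phi_Y(\eta)=\int_{\M_Y}\Theta\wedge\ev_-^*\eta .
\]
These are well defined by Lemma \ref{finite}. That lemma also shows that a series converges if its $m$th term has $m$ factors of $H$ and its other factors preserve $a$, $k$, $I$ and $s$.

\begin{prop}\label{chain}
The operator $\bD=d+H$ satisfies
\[
\bD^2=0,\qquad \bD\phi_X=0,\qquad \Phi_Y\circ\bD=0,\qquad \Phi_Y(\phi_X)=TW_Z(\al).
\]
\end{prop}
\pf The form $\Theta$ is closed, even and multiplicative. So by Fubini's theorem, integration over $\M'\circ\M''$ is the composite of the operations defined by $\M'$ and $\M''$. Now apply Stokes' theorem to the four formulas of Proposition \ref{boundary}. The fiber dimension in (\ref{stokes}) is odd for $\M_W$ and even for $\M_X$, which gives
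\[
Hd+dH=-H^2\qquad\mbox{and}\qquad -d\phi_X=H\phi_X .
\]
On $\M_Y$ we obtain $\Phi_Y(d\eta)=-\Phi_Y(H\eta)$. On $\M_Z$ we obtain $0=\int d\Theta=\Phi_Y(\phi_X)-TW_Z(\al)$. \qed

We now pass to cohomology. The bundle $\L$ is unitary, so Hodge theory provides the inclusion $\iota:\bF\to\F$ of harmonic forms, the harmonic projection $p$, and an operator $K$ with
\[
1-\iota p=dK+Kd,\qquad K^2=0,\qquad K\iota=0,\qquad pK=0.
\]
Set
\begin{equation}\label{hpl}
\iota'=(1+KH)^{-1}\iota,\qquad p'=p\,(1+HK)^{-1},\qquad K'=K(1+HK)^{-1},\qquad Q=pH\iota'.
\end{equation}
The homological perturbation lemma \cite{g} applies because $(d+H)^2=0$ and these series converge. It states that
\begin{equation}\label{hpl2}
Q^2=0,\quad \bD\iota'=\iota'Q,\quad p'\bD=Qp',\quad p'\iota'=1,\quad 1-\iota'p'=\bD K'+K'\bD .
\end{equation}
In particular $H(\bF,Q)\cong H(\F,\bD)$.

\begin{defn}
The relative invariants are represented by
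\begin{align*}
TW^V_X(\al_X)&=p'\phi_X=p\phi_X-pHK\phi_X+\cdots,\\
TW^V_Y(\al_Y)&=\Phi_Y\iota'=\Phi_Y\iota-\Phi_YKH\iota+\cdots,
\end{align*}
and $TW^V_X*TW^V_Y$ is the value of the second on the first.
\end{defn}

By Poincar\'e duality, $*$ is a sum of intersection pairings on the spaces $V^\ell$ with weights $|s|/|\Aut(s)|$; we have placed the factor $|s|$ in $\ev_!$. This is the convolution of \cite{ip2}. The factor $\la^{2\ell}$ that appears there is absent because we use the Euler characteristic of the punctured domain. Each coefficient of (\ref{main}) is thus a finite sum of products of numbers attached to $X$ and numbers attached to $Y$.

\medskip\noindent{\bf Proof of the Sum Theorem.} By Proposition \ref{chain} and (\ref{hpl2}), the element $p'\phi_X$ is $Q$-closed and the functional $\Phi_Y\iota'$ vanishes on the image of $Q$. Moreover
\[
\Phi_Y\iota'p'\phi_X=\Phi_Y\phi_X-\Phi_Y\bD K'\phi_X-\Phi_YK'\bD\phi_X=TW_Z(\al).
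\]
This proves (b).

For (a) and (c), join two sets of choices by a path with parameter $\sigma\in[0,1]$. Equivalent extensions $\al_i$ and $\al_i+d\gamma$ are joined by the closed form $\al_i+d(\sigma\gamma)$, and a relative coboundary does not change $\mathrm{hol}$. To perturb the family, cut off the given data near the two ends of $[0,1]$, and add data whose cutoffs vanish at both ends. We do this first for kind $W$, without reference to $X$ or $Y$.

The proof of Proposition \ref{local} gives surjectivity at fixed $\sigma$, so $(\sigma,\rho,\ev_+)$ is a submersion. Taking fiber products over $[0,1]\times\bV$, we obtain a complex $(\wt\F,\wt\bD)$ of forms on that space. We also obtain a cycle $\wt\phi_X$ and a chain map $\wt\Phi_Y$ to the $\Lambda$-valued forms on $[0,1]$. These restrict to the given objects under the restriction maps $r_0$ and $r_1$.

Each $r_i$ is a surjective chain map. On its kernel, integration in $\sigma$ gives an operator $K_i$ with $dK_i+K_id=1$. Then
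\[
\wt\bD K_i+K_i\wt\bD=1+\wt HK_i+K_i\wt H
\]
is invertible, so the kernel is acyclic. Hence $r_1r_0^{-1}$ is an isomorphism on homology, and it depends only on the path of neck data. It carries the class of $r_0\wt\phi_X$ to the class of $r_1\wt\phi_X$. It also preserves the functionals, because the degree zero part of $\wt\Phi_Y(\eta)$ is constant in $\sigma$ when $\wt\bD\eta=0$. This proves (c).

If the neck datum is fixed, use the constant path in kind $W$. Pullback $\F\to\wt\F$ is then a chain map and a right inverse to both $r_0$ and $r_1$. The isomorphism is therefore the identity, which proves (a).

Finally, suppose that the forms on $S$ are pulled back from $V$. Rotating a level in $W$ preserves the collapsed maps and all cylindrical objects, so it preserves (\ref{eq}). The simultaneous rotation of all levels defines a vector field on the branches of $\M_W$. It has no zeros. Indeed, if an infinitesimal rotation of a level were a reparametrization plus a translation, every component of that level would be a trivial cylinder.

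This vector field annihilates $\Theta$, $e^*\mathrm{vol}_\ep$ and all forms pulled back by $\ev_\pm$. Every top degree form built from these therefore vanishes, so $H=0$ and $Q=0$. The same argument applies to the parts of $\M_X$ and $\M_Y$ where some $\rho_j<0$, if we rotate the levels in $W$ beyond that gap. What remains of $\phi_X$ and $\Phi_Y$ are the integrals over the perturbed spaces of curves in $X^\circ$ and $Y^\circ$ with prescribed contact orders. These integrals are the usual relative invariants, with coefficients twisted by $c$. This proves (d). \qed

\begin{remark}\label{domain}\rm
The invariants of \cite{ip2} also record the class of the domain in the space $\wt\M$ of possibly disconnected stable curves. This requires no further geometry. With unstable connected components sent to points, stabilization is smooth on each branch. On a face, it is the attaching map applied to the stabilizations of the two sides. So take $\F$ to consist of the symmetric forms on $V^\ell$ with values in currents on the space of curves with $\ell$ punctures, and include pushforward by the attaching map in $H$ and $\Phi_Y$. Proposition \ref{chain} then follows from Proposition \ref{boundary} as before, and it gives $TW_Z(\al)=[\Phi_Y(\phi_X)]$ in $H_*(\wt\M)$.
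\end{remark}

\section{Dependence on the Gluing Map}

The relative invariants of \cite{ip1} are homology classes in spaces built from the smooth pair $(X,V)$. They, and any topological operation combining them, are unchanged by a smooth isotopy of the gluing map. We now show that the invariants of the sum can change. The example is in the spirit of Rubin-Blaier's quantum Johnson homomorphism \cite{r}, which also uses blowups of $\P^3$ along curves.

Let $\varphi$ be a symplectomorphism of a closed manifold $M$, with mapping torus $M_\varphi$. Then $Z_\varphi=S^1\times M_\varphi$ is the symplectic sum of $X=Y=M\times\P^1$ along $V=M\times\{0,\infty\}$, glued by the identity on one component and by $\varphi$ on the other.

\begin{theorem}\label{nogo}
There are a simply connected projective threefold $M$, a class $A\in H_2(M)$, and a symplectomorphism $\varphi$ that is smoothly isotopic to the identity, with the following property. The genus zero four-point invariants of $Z_\varphi$ and $Z_{\rm id}$ in the class $A$ are non-isomorphic alternating forms on $H^3$.
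\end{theorem}
\pf Let $\mathcal P$ be the manifold of smooth curves of genus $g\ge3$ and degree $2g+1$ in $\P^3$. Such a curve, together with a Teichm\"uller marking, is given by a point of Teichm\"uller space, a line bundle and four sections. These data form the complement of a proper analytic subset in a connected complex manifold. Hence $\pi_1(\mathcal P)$ maps onto the mapping class group of the base curve $C$. Let $\Pi\subset\pi_1(\mathcal P)$ be the preimage of the Torelli group.

Let $M$ be the blowup of $\P^3$ along $C$. It is simply connected, with $b_2=b_4=2$ and $H_3(M)\cong H_1(C)$. The blowups form a smooth projective family over $\mathcal P$. So each element of $\Pi$ has a monodromy $\psi$ on $C$ and, by symplectic parallel transport, a monodromy $\varphi$ on $M$. The latter acts trivially on homology. We obtain a homomorphism from $\Pi$ to the group $T_M$ of smooth isotopy classes of homologically trivial diffeomorphisms.

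By Sullivan's theorem (\cite{s}, Theorems 10.3 and 13.3; see also the statement in \cite{h}), $T_M$ maps with finite kernel onto an arithmetic subgroup of a unipotent group $U$. This $U$ is an extension of a group of homotopy classes of automorphisms of the minimal model of $M$ by a quotient of $H^3(M;\Q)$. The Lie algebra of that automorphism group is the degree zero cohomology of the complex of derivations of the model. Filtering by generators gives
\[
\dim U\le b_3+\sum_j b_j\,\mathrm{rank}\,\pi_j(M).
\]
The rank of $\pi_j(M)$ is at most the dimension of the degree $j-1$ part of the tensor algebra on the desuspended reduced homology. That algebra has $2g$ generators of degree two and five other generators. So the ranks of $\pi_3$ and $\pi_4$ are $O(g)$, the rank of $\pi_6$ is $O(g^2)$, and $\dim U=O(g^2)$. Every abelian quotient of a subgroup of $T_M$ therefore has rank $O(g^2)$.

Write $H_C=H_1(C;\Q)$ and let $\w_C\in\bigwedge^2H_C$ be the intersection form. The Johnson homomorphism \cite{j} maps the Torelli group of $C$ onto a lattice in $\bigwedge^3H_C/(H_C\wedge\w_C)$, of rank $\binom{2g}3-2g$. It can be described as follows. The mapping torus $C_\psi$ has first homology $H_C\oplus\Q t$, and its triple cup product is
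\[
t\wedge\w_C+\Upsilon\ \in\ \textstyle\bigwedge^3H_1(C_\psi),
\]
where $\Upsilon\in\bigwedge^3H_C$ represents the Johnson image of $\psi$, up to a nonzero factor. Comparing ranks, we see that for large $g$ the Johnson homomorphism cannot vanish on the kernel of $\Pi\to T_M$. Fix an element of that kernel on which it is nonzero. Then $\varphi$ is smoothly isotopic to the identity, and $\Upsilon\notin H_C\wedge\w_C$.

Let $A$ be the class of a fiber of the exceptional divisor. Give $Z_\varphi\to T^2$ a tame almost complex structure that makes the projection holomorphic and restricts on the fibers to the complex structures of the family. Every holomorphic sphere lies in a fiber. One in the class $A$ has degree zero in $\P^3$, so it is a fiber of the exceptional divisor. These spheres are regular, since their normal bundles are extensions of $\mathcal O$ by $\mathcal O\oplus\mathcal O(-1)$. Their moduli space is $\mathcal N=S^1\times C_\psi$.

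Let $\varpi:\mathcal E\to\mathcal N$ be the universal sphere and $i:\mathcal E\to Z_\varphi$ its embedding. For classes $\al_j\in H^3(Z_\varphi)$,
\[
GW_{A,0}(\al_1,\dots,\al_4)=\pm\int_{\mathcal N}\ \prod_{j=1}^4\varpi_!\,i^*\al_j .
\]
The map $\varpi_!i^*:H^3(Z_\varphi)\to H^1(\mathcal N)$ is onto, because it sends $i_!\varpi^*x$ to $-x$. So, as an element of $\bigwedge^4H_3(Z_\varphi)$, the invariant is, up to sign, the image under an injective linear map of
\[
\Omega=\theta\wedge(t\wedge\w_C+\Upsilon),
\]
where $\theta$ is the class of the $S^1$ factor. The same holds for $Z_{\rm id}$, with $\Upsilon=0$.

The dimension of the space of vectors $v$ with $v\wedge\Omega=0$ is preserved by injective linear maps, since $\Omega\neq0$. For $Z_{\rm id}$ that space contains both $\theta$ and $t$. For $Z_\varphi$, write $v=x\theta+yt+v_0$ with $v_0\in H_C$. Then $v\wedge\Omega=0$ implies $y\Upsilon=v_0\wedge\w_C$, which forces $y=0$ and then $v_0=0$. The space is therefore one dimensional, and the two forms are not isomorphic. \qed

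Thus, once the separation hypothesis is dropped, the relative invariants must remember more about $V$ than its smooth structure and its homological invariants. In the Sum Theorem that information is carried by the neck datum, which $\varphi$ need not preserve.

\end{document}
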